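\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbf P}
\newcommand{\MM}{\mathbf M}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theocite}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The diameter of a random translation surface of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Abelian differential defines a flat metric on a Riemann surface. We prove that a surface of genus $g$ and area one, chosen at random for the Masur--Veech measure, has diameter $(1+o(1))\log g/\sqrt{8\pi g}$ with probability tending to one.

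We cut the surface into rectangles. Their areas are independent exponential variables, and their heights form the stationary measure of a Markov chain on a random graph. We show that this model accounts for almost all of the Masur--Veech volume, and then measure distances in the model.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Known results}

A \emph{translation surface} is a closed Riemann surface with a nonzero holomorphic one-form. The form defines a flat metric with cone angle $2\pi(m+1)$ at a zero of order $m$. The surfaces of genus $g$ whose labelled zeros have orders $\mu=(m_1,\dots,m_n)$ form a stratum $\cH(\mu)$. Period coordinates give it a Lebesgue measure $\nu$. The surfaces of area one carry the induced \emph{Masur--Veech measure}, whose mass is $\Vol(\mu)=2\dim_{\mathbb C}\cH(\mu)\cdot\nu(\area\le1)$. Almost every surface of genus $g$ lies in the principal stratum $\cH(1^{2g-2})$. A \emph{random translation surface} will mean a random surface in this stratum.

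The volumes are understood in large genus. The following was proved in \cite{CMZ} for the principal stratum.

\begin{theocite}[Aggarwal \cite{A}]
Uniformly in $\mu$, $\ \Vol(\mu)=(4+O(1/g))\prod_i(m_i+1)^{-1}$.
\end{theocite}

The expected number of saddle connections of a given kind and of length at most $L$, on a surface of area one, is $c\pi L^2$, where $c$ is a Siegel--Veech constant.

\begin{theocite}[\cite{EMZ}, \cite{CMSZ}]
In a connected stratum, count the saddle connections joining the first two zeros. If homologous ones are counted once, then $c=(m_1+1)(m_2+1)$. If only those homologous to no other are counted, then $c=(m_1+m_2+1)\Vol(m_1+m_2,m_3,\dots)/\Vol(\mu)$.
\end{theocite}

Mirzakhani \cite{Mi} proved that a Weil--Petersson random hyperbolic surface has diameter of order $\log g$. The flat question was taken up by Masur, Rafi and Randecker. The \emph{covering radius} is the largest distance from a point to the set of zeros.

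\begin{theocite}[Masur--Rafi--Randecker \cite{MRR}]
For large $g$ and in every stratum, the expected covering radius of a surface of area one is at most $20\sqrt{\log g/g}$.
\end{theocite}

This bounds the diameter when there is a single zero. They raise the problem of the diameter in the other strata, and point out that it is not clear whether it even tends to zero. Bowen, Rafi and Vallejos \cite{BRV} have since announced the local limit of a random translation surface, which they call the Poisson translation plane. They also announce that two given zeros are within distance $L$ with probability at most $Cg^{-1}e^{4L\sqrt{\pi g}}$. This gives the lower bound $(1-o(1))\log g/\sqrt{16\pi g}$ for the diameter. We know of no earlier upper bound tending to zero in the principal stratum.

One step of our proof resembles the method of Bauer and Goujard \cite{BG}, which builds on \cite{EMZ} and refines results of Vorobets \cite{Vo}. They write the Masur--Veech measure as a product in which the cylinders of a configuration have coordinates of their own. The areas of these cylinders then follow Beta laws, and the volumes of strata serve only as normalizing constants. A similar splitting holds for a family of rectangles that fills the whole surface.

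\subsection{Statement of results}

We show in section~\ref{sec:distances}:

\begin{theorem}\label{th:diam}
Let $X_g$ be a random translation surface of genus $g$ and area one. Then
\[
\frac{\sqrt{8\pi g}}{\log g}\,\diam(X_g)\longrightarrow 1\qquad\text{in probability as }g\to\infty .
\]
\end{theorem}

\begin{remark}
(a) The number $\sqrt{8\pi g}$ is the rate of exponential growth of balls in the Poisson translation plane at this scale. The main content of the theorem is that, to first order, no point of the surface is slower than this.

(b) The convergence is in probability. The question in \cite{MRR} is phrased for the expected diameter and for all strata. We do not prove the uniform integrability needed to pass to the expectation, and we treat only the principal stratum.
\end{remark}

The proof rests on an explicit model. Put $n=2g-2$, $K=2n$ and $N=K+3$. Take $n$ vertices, called \emph{zeros}, with two indices each, and one more vertex $*$ with three indices $\alpha,\beta^+,\beta^-$. Let $\rho$ be the permutation of these $N$ indices that exchanges the two indices of each zero and acts on the others as the cycle $(\alpha\,\beta^+\beta^-)$. Each index names one \emph{in-slot} and one \emph{out-slot} at its vertex.

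A permutation $\sigma$ defines a directed graph $G$, with an edge from the out-slot $u$ to the in-slot $\sigma(u)$. We name each edge after its in-slot and call it a \emph{rectangle}. Let $\cS$ be the set of $\sigma$ such that $\sigma$ and $\sigma\rho$ are both $N$-cycles. Under the probability $\PP$ we choose independently:
\begin{itemize}
\item $\sigma$ uniformly in $\cS$, and $\beta$ uniformly in $\{\beta^+,\beta^-\}$;
\item $p_v$ uniformly in $[0,1]$ for each rectangle $v$, except that $p_{\beta^+}=0$ and $p_{\beta^-}=1$;
\item $A_v$ exponentially distributed with mean one, for each $v$.
\end{itemize}
Define a stochastic matrix $P$ on the rectangles by $P(v,\sigma v)=p_v$ and $P(v,\sigma\rho v)=1-p_v$. Let $h$ be its stationary measure, normalized to have mass $2N$. In section~\ref{sec:method} we glue from these data a translation surface with a marked point. In it, $v\ne\beta$ is a rectangle of area $A_v$ and of height proportional to $h_v$. We show in section~\ref{sec:mass}:

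\begin{theorem}\label{th:model}
Let $\Omega_n$ be sets of data with $\PP(\Omega_n)\to1$. Then a random translation surface with a uniform marked point is glued from data in $\Omega_n$ with probability tending to one.
\end{theorem}

Here the area of the surface is randomized as in section~\ref{sec:method}.

Several ideas are borrowed. The rectangles are those of Veech \cite{Ve}. The change of variables from flows to transition probabilities appears in the study of Dirichlet environments \cite{Sa}. Our computation of the total mass resembles small subgraph conditioning \cite{RW}, and a link between volume asymptotics and pairs of long cycles is in \cite{DGZZ}. Stationary measures of random directed graphs are approximated locally in \cite{BCS}. Growing two balls until they meet is the method of \cite{BF}, used for hyperbolic surfaces in \cite{BCP}. The lower bound uses the surgeries of \cite{EMZ,BRV}.

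\subsection{Notation}\label{sec:notation}

We weight $\nu$ by $e^{-\area}$. With $k(\mu)=\sum(m_i+1)$, the total mass is
\begin{equation}\label{eq:Z}
Z(\mu)=\tfrac12\,k(\mu)!\,\Vol(\mu)=(2+O(1/g))\,k(\mu)!\prod_i(m_i+1)^{-1}.
\end{equation}
The area then has the Gamma law of parameter $k(\mu)+1$. It is independent of the surface rescaled to area one, which has the Masur--Veech law. In the principal stratum $k(\mu)=K$, so Theorem~\ref{th:diam} says that $\diam X=(1+o(1))\log n/\sqrt{2\pi}$ for this weight.

``With high probability'' (whp) means with probability $1-o(1)$ as $n\to\infty$. The letters $c,C$ denote positive constants. We put
\begin{gather*}
R=\Big\lfloor\frac{\log n}{20}\Big\rfloor,\qquad r=\Big\lceil\frac{\log n}{(\log\log n)^{3/4}}\Big\rceil,\qquad t=\Big\lceil\frac{20\log n}{\log\log n}\Big\rceil,\\
\zeta=e^{-\sqrt{\log n}},\qquad \eta=(\log n)^{-1/10}.
\end{gather*}
Thus $t=o(r)$, $r=o(R)$ and $C^r=n^{o(1)}$.

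Balls and cycles in $G$ ignore orientations unless we call them directed. A \emph{defect} is a cycle of $G$ or the vertex $*$. A vertex is \emph{clean} if its ball of radius $r$ contains no defect. The \emph{parents} of a rectangle are the rectangles that end at its tail, and \emph{ancestors} are defined by iteration. The \emph{weight} of a directed walk is the product of its transition probabilities. We put $h^{(s)}=2\cdot\one P^s$, where $\one$ is the row vector of ones.

We write $\PP_0$ for the variant of $\PP$ in which $\sigma$ is uniform among all permutations. By Lemma~\ref{lem:edges}, $\PP\le N^2\PP_0$. Standard facts are collected in section~\ref{sec:toolbox}.

\section{Rectangles and their areas}

\subsection{General method}\label{sec:method}

Let $X\in\cH(1^n)$. Let $I$ be a horizontal segment that starts at a regular point $o$, goes to the right and ends at $o'$. From every zero, and from $o$ and $o'$, draw all vertical segments until they first meet $I$. These \emph{prongs} cut $X\setminus I$ into $N$ rectangles. Each vertical side of a rectangle consists of an upper and a lower prong issuing from one point. We regard $o$ and $o'$ as a single vertex $*$, and each rectangle as an edge directed from left to right.

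At a zero two rectangles arrive and two leave. Number those that arrive, which can be done in $2^n$ ways in all. Then number those that leave so that the upper prong of the in-slot $v$ is the upper prong of the out-slot $v$. The lower prong of the in-slot $v$ is then the lower prong of the out-slot $\rho(v)$.

The same rule holds at $*$ with the following names. The rectangle to the left of $o$ is $\alpha$. The one with upper right corner $o'$ is $\beta^+$, and its upper prong has length zero. The one with lower right corner $o'$ is $\beta^-$, and its lower prong has length zero.

Let $y_v$, $\lambda_v$ and $A_v=\lambda_vy_v$ be the height, width and area of $v$. Let $p_vy_v$ be the length of the upper prong on its right side. The two vertical sides of a rectangle have equal length, so $yP=y$. The upper sides follow each other along $I$ in the order $\sigma$, and the lower sides in the order $\sigma\rho$. Hence $\sigma\in\cS$.

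The total length $V$ of the prongs issuing from zeros is a nonincreasing step function of $|I|$. We take the shortest $I$ with $V\le 2K$. Then $o'$ is the foot of a prong, and we view the decomposition as the limit of those for slightly longer segments. One of $\beta^\pm$, called $\beta$, has width zero, and its tail is a zero. The last jump of $V$ is the height of the other one, called $\beta'$. So our choice of $I$ is expressed by
\begin{equation}\label{eq:section}
V\le 2K<V+y_{\beta'} .
\end{equation}
Conversely, any data with these properties and positive heights glue to a triple $(X,o,\text{numbering})$, and can be read off from that triple.

Give the triples the measure $e^{-\area}\dd\nu(X)\,\dd o$, and let $\MM$ be its normalization. Under $\MM$ the rescaled surface has the Masur--Veech law, the area is $(1+o(1))K$ whp, and $o$ is uniform given $X$. By \eqref{eq:Z} and Lemma~\ref{lem:edges}, the total mass before normalization is
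\begin{equation}\label{eq:total}
2^n(K+1)Z(1^n)=(2+o(1))K\cdot K!=(1+o(1))|\cS| .
\end{equation}
Let $\Delta=\prod(1-\xi)$, where $\xi$ runs over the eigenvalues of $P$ with the eigenvalue $1$ omitted once.

\begin{proposition}\label{prop:product}
Let $\Omega$ be a set of data on which $h$ is unique and positive, $\max h=o(n)$ uniformly, and the tail of $\beta$ is a zero. Then the triples glued from $\Omega$ have $\MM$-probability $(2+o(1))\,\EE[\one_\Omega/\Delta]$. Their heights are $y=(1+o(1))h$.
\end{proposition}

\begin{proof}
The widths $\lambda_v$ with $v\neq\beta$ are integral combinations of real parts of periods of $(X,o)$, and conversely. The same holds for the prong lengths $f$, subject to $yP=y$, and the imaginary parts. Indeed $I$ and the prongs cut $X$ into discs. So $\dd\nu\,\dd o=\dd\lambda\,\dd f$, where $\dd f$ gives covolume one to the integral solutions of $yP=y$.

The widths split off:
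\[
e^{-\area}\,\dd\lambda=\prod_{v\ne\beta}y_v^{-1}e^{-A_v}\,\dd A_v .
\]
For $v\ne\beta^\pm$, the two prongs on the right of $v$ contribute $y_v\,\dd y_v\,\dd p_v$. The equations $yP=y$ are given by the incidence matrix of a connected graph, which is totally unimodular. So $\dd f$ is obtained by inserting a Dirac mass for each equation except the one at some fixed $u$.

Integrating over the $y_v$ with $v\ne u$ divides by the principal minor of $\mathrm{Id}-P$ that omits $u$. This minor equals $\varpi_u\Delta$, where $\varpi=h/2N$. Write $y=S\varpi$, so that $\dd y_u=\varpi_u\,\dd S$. The measure becomes
\[
\frac{1}{\Delta}\,\frac{\dd S}{S\varpi_{\beta'}}\ \prod_{v\ne\beta^\pm}\dd p_v\ \prod_{v\ne\beta}e^{-A_v}\dd A_v .
\]
We have $V=\theta S$ with $\theta=1-\varpi_\alpha-\varpi_{\beta^+}-\varpi_{\beta^-}=1-o(1)$. So \eqref{eq:section} forces $S=(2+o(1))N$, and the integral over $S$ is $\varpi_{\beta'}^{-1}\log(1+\varpi_{\beta'}/\theta)=1+o(1)$. Sum over $\sigma$ and over the two values of $\beta$, and divide by \eqref{eq:total}.
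\end{proof}

Theorem~\ref{th:model} therefore needs only a lower bound for $1/\Delta$ on typical data. The known total volume leaves no room for anything else. Until section~\ref{sec:mass} we work under $\PP$.

\subsection{The graph}

\begin{lemma}\label{lem:graph}
There is $c_1>0$ such that whp:
\begin{enumerate}
\item[(a)] every ball of radius $R$ contains at most one defect, and only $n^{o(1)}$ vertices are not clean;
\item[(b)] every set $W$ of vertices with $\log n\le|W|\le 2n/3$ is joined to its complement by at least $c_1|W|$ edges;
\item[(c)] $\sum A_v\le4\log n$ along every simple path with at most $4r$ edges;
\item[(d)] all entries of $P^t$ are at most $\zeta^{10}$.
\end{enumerate}
Moreover, for every $\eps>0$ there is $c_2>0$ such that, with probability at least $1-\eps-o(1)$, all entries of $P^{R-1}$ are at most $n^{-2c_2}$.
\end{lemma}

\begin{proof}
Two defects in a ball of radius $R$ lie in a connected subgraph with at most $4R+2$ edges, made of a bounded number of paths. By Lemma~\ref{lem:edges}, the expected number of such subgraphs is at most $R^C3^{4R}/n=o(1)$. Likewise the expected number of cycles of length at most $2r+1$ is at most $C^r$. This gives (a).

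Part (b) is the usual expansion estimate \cite{Bo}. Under $\PP_0$, up to a polynomial factor that accounts for $*$, the expected number of sets of $s\le n/2$ vertices that send $b$ edges to their complement is at most $\binom ns\binom{2s}b\binom{2n}b/\binom{2n}{2s}$. This is at most $(s/n)^{s/2}$ if $b/s$ is small enough. The sum over $s\ge\log n$ is smaller than any power of $n$. Larger sets are handled by taking complements.

For (c), there are $nC^r$ paths, and each fails with probability at most $2^{4r}n^{-2}$.

For the last two claims, let $s<R$, $m=\lfloor s/3\rfloor$ and $0<c<1/10$. A product of $\ell$ independent uniform variables exceeds $e^{-x}$ with probability at most $x^\ell/\ell!$. So the expected number of walks of $m$ steps, without a repeated rectangle and of weight above $e^{-cm}$, is at most $4N(6c)^{m-2}$. Here we allow for the two fixed values $p_{\beta^\pm}$. Similarly, the expected number of directed cycles of any length $\ell\le R$ that avoid $*$ and have weight above $e^{-c\ell}$ is $O(c)$.

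Suppose that there are no such walks or cycles. By (a), a walk of $s$ steps consists of a part without repetition, some full turns around one cycle, and another part without repetition. One of the three has at least $m$ steps, so the walk has weight at most $e^{-cm}$. By (a) again, at most two walks of $s$ steps have the same ends. So all entries of $P^s$ are at most $2e^{-cm}$.

Take $s=t$ and $c=(\log n)^{-1/4}$ for (d). Take $s=R-1$ and a small constant $c$ for the last claim.
\end{proof}

\subsection{The heights}

\begin{lemma}\label{lem:local}
With high probability, for all $v$ and all $s\le1/\zeta$ we have $h^{(s)}_v\le\log^3n$. If also $s\ge t$, then $|h^{(s)}_v-h^{(t)}_v|\le\zeta^2$.
\end{lemma}

\begin{proof}
Put $d^{(s)}=h^{(s+1)}-h^{(s)}=d^{(0)}P^s$. Call $w$ \emph{$s$-regular} if the directed paths with at most $s+1$ edges that end with $w$ form a tree avoiding $*$. In that case $h^{(s)}_w$ has the law of $Y_s$ in Lemma~\ref{lem:gamma}. Given the weights $P^s(u,w)$, the variables $d^{(0)}_u$ that enter $d^{(s)}_w$ are independent, centred and bounded. By Lemma~\ref{lem:gamma} and Hoeffding's inequality, whp all $s\le t$ and all $s$-regular $w$ satisfy
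\begin{equation}\label{eq:regular}
h^{(s)}_w\le C\log n,\qquad |d^{(s)}_w|^2\le C\log n\sum_uP^s(u,w)^2 .
\end{equation}

Now let $v$ be arbitrary and $s\le t$. Follow all walks backwards from $v$. Stop a walk after $i$ steps as soon as its current rectangle $w$ is $(s-i)$-regular, or when $i=s$. A walk that is not stopped must lead to the unique nearby defect, so there are $O(1)$ such walks of each length. Hence there are $O(t)$ stopped walks, and $h^{(s)}_v\le Ct\log n$.

Take $s=t$. A stopped walk of weight $\omega$ contributes $\omega d^{(t-i)}_w$ to $d^{(t)}_v$. By Lemma~\ref{lem:graph}(d), $\omega P^{t-i}(u,w)\le\zeta^{10}$ for all $u$. By \eqref{eq:regular} the contribution is at most $C\zeta^5\log n$. So $|d^{(t)}_v|\le\zeta^4$ for all $v$.

Finally, $P$ has nonnegative entries, so $|d^{(t+s)}_v|=|(d^{(t)}P^s)_v|\le\zeta^4h^{(s)}_v/2$. Both claims follow by induction on $s$.
\end{proof}

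Call a zero \emph{good} if, for both rectangles $v$ that arrive at it, $A_v\le1/\eta$ and the numbers $p_vh^{(t)}_v$ and $(1-p_v)h^{(t)}_v$ lie in $[\eta,1/\eta]$. This depends only on these two rectangles and on their ancestors of depth at most $t$.

\begin{lemma}\label{lem:good}
Fix $\eps_0>0$. With high probability, in every connected set of at least $r/10$ clean zeros, the proportion of zeros that are not good is at most $\eps_0$.
\end{lemma}

\begin{proof}
Fix a large integer $j$ and then a small $\eps_1$. Put $a=1/(20(j+3))$ and $\theta=(\log n)^{-a}$. Put $k=\lceil3\log n/(a\eps_1\log\log n)\rceil$, which is $o(r)$. A tour around a spanning tree covers a connected set of size $s\ge k$ by at most $4s/k$ connected subsets of size $k$. So it suffices to treat connected sets $W$ of exactly $k$ clean zeros, with $\eps_0/4$ in place of $\eps_0$. There are $n^{1+o(1)}$ of them.

Such a set spans a tree. Of the $2k$ rectangles that arrive in $W$, exactly $k+1$ come from outside, and we call these \emph{external}. Their values $h^{(t)}$ are independent copies of $Y_t$, independent of the $p_v$ and $A_v$ of all $2k$ rectangles.

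Call one of the $2k$ rectangles \emph{exceptional} if $p_v\notin[\theta,1-\theta]$, or if $A_v>1/\eta$, or if it is external and $h^{(t)}_v<\theta$. These events are independent and have probability at most $4\theta$. So, except with probability $n^{-3+o(1)}$, at most $\eps_1k$ rectangles are exceptional. By Lemma~\ref{lem:gamma} we may also assume that the external values add up to at most $k/\theta$. By Lemma~\ref{lem:local}, $h^{(t)}$ agrees on $W$, up to $O(k\zeta^2)$, with the flow generated by the external values.

\emph{Lower bounds.} Let $W_i$ be the set of zeros all of whose backward paths of length $i$ stay in $W$. Each zero of $W_{i+1}$ receives two edges from within the forest $W_i$, so $|W_j|\le2^{-j}k$. A rectangle whose tail is not in $W_j$ is reached from an external rectangle in at most $j+1$ steps. If no rectangle on the way is exceptional, its two prongs are at least $\theta^{j+3}/2\ge\eta$. So the lower bounds fail at no more than $(2^{1-j}+2^{j+3}\eps_1)k$ zeros.

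\emph{Upper bounds.} Since $W$ is a tree, the chain reaches a given rectangle after passing $m$ nonexceptional ones with probability at most $(1-\theta)^m$. So, from any start, it visits on average at most $C\theta^{-1}\log k$ nonexceptional rectangles before it leaves $W$. The sum of $h^{(t)}$ over those rectangles is therefore at most $Ck\theta^{-2}\log k$. Only $o(k)$ of the terms exceed $1/\eta$.
\end{proof}

\begin{lemma}\label{lem:mixing}
Let $Q=(\mathrm{Id}+P)/2$. There is an integer $J$ with $\log^2n\le J\le\log^Cn$ such that, whp, $h$ is unique and every row of $Q^J$ is within $n^{-10}$ of $h/2N$ in $\ell^1$. Moreover $|h_v-h^{(t)}_v|\le2\zeta^2$ for all $v$.
\end{lemma}

\begin{proof}
Let $P'$ be the chain that jumps to a uniform rectangle with probability $\kappa=\sqrt\zeta$ and otherwise follows $P$. Its stationary measure of mass $2N$ is $h'=\kappa\sum_s(1-\kappa)^sh^{(s)}$. By Lemma~\ref{lem:local}, $|h'-h^{(t)}|\le\zeta^{1/3}$. Also $h'\ge2\kappa$.

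Put $F(S)=\sum_{u\in S,v\notin S}h'_uP(u,v)$. We claim that $F(S)\ge h'(S)/\log^Cn$ whenever $|S|\le N/2$. Call two rectangles adjacent if they share a vertex. Both sides of the claim are additive over components, so we may assume that $S$ is connected. We work on the last event of Lemma~\ref{lem:graph}. The exponent $C$ will not depend on its parameter $\eps$, so the claim holds whp.

Suppose that $|S|\le n^{c_2}$. From any start, $P'$ is outside $S$ after $R-1$ steps with probability at least $1/2$. By stationarity, $F(S)+\kappa h'(S)\ge h'(S)/2R$.

Suppose that $|S|>n^{c_2}$. Let $W$ be the connected set of vertices touched by $S$. Let $W_0$ be the set of those touched only by $S$, so that $|W_0|\le N/4$. Either $|W_0|\le|W|/2$, or Lemma~\ref{lem:graph}(b) applies to $W_0$. In both cases $|W\setminus W_0|\ge c|W|$.

Remove from $W$ the vertices that are not clean, and then the components of size less than $r/10$. This removes $n^{o(1)}$ vertices. By Lemma~\ref{lem:good} with small $\eps_0$, at least $c|S|$ zeros of $W\setminus W_0$ are good. At each of them some prong separates $S$ from its complement. Hence $F(S)+F(S^c)\ge c\eta|S|$. By stationarity the two terms differ by $O(\kappa|S|\log^3n)$. Since $h'(S)\le2|S|\log^3n$, the claim follows.

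So $P'$ has conductance at least $\log^{-C}n$. By \eqref{eq:cheeger}, its lazy version is within $1/8$ of equilibrium in total variation after $J_0=\lceil\log^{C'}n\rceil$ steps. Since $J_0\kappa\to0$, any two rows of $Q^{J_0}$ are within $1/2$ of each other. Take $J=J_0\lceil20\log n\rceil$. Then $h$ is within $n^{-8}$ of $2\cdot\one Q^J$, which is a binomial average of the $h^{(s)}$ with $s\le J$. The last claim follows from Lemma~\ref{lem:local}.
\end{proof}

The next lemma controls the length of $I$.

\begin{lemma}\label{lem:length}
With high probability $h$ is positive, and the variables $K^{-1}\sum_vA_v/h_v$ are tight.
\end{lemma}

\begin{proof}
Call $u$ \emph{low} if $h^{(t)}_u<\zeta$. If $u$ is not low, then $h_u\ge h^{(t)}_u/2$ by Lemma~\ref{lem:mixing}. We may assume that all random $p_u$ lie in $[n^{-2},1-n^{-2}]$.

Condition on $\sigma$ and let $v$ have a clean tail. If neither parent of $v$ is low, then $1/h_v\le2/h^{(t+1)}_v$, which has mean at most $2$ by Lemma~\ref{lem:gamma}. Otherwise let $j\ge1$ be the least depth at which $v$ has an ancestor $u$ that is not low. The ancestors of a given depth are low independently, each with probability at most $\zeta$. So whp $j\le\log_2\log n+1$ for all $v$.

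We have $1/h_v\le2/(\omega h^{(t)}_u)$, where $\omega$ is the weight of the path from $u$ to $v$. Moreover $m_j=\max(1,2^{j-1}-1)$ rectangles off this path are low. For $j=1$ this is the other parent, and for $j\ge2$ these are the other ancestors of depth $j-1$. They are independent of $\omega$ and of $h^{(t)}_u$. So this case contributes a mean of at most $\sum_j2^{j+1}(2\log n)^j\zeta^{m_j}=o(1)$. Thus whp $1/h_v\le b_v$ for all $v$ with clean tail, where $\EE[b_v\mid\sigma]\le3$.

Each of the remaining $n^{o(1)}$ rectangles has an ancestor $u$ with clean tail. We reach it in at most $2r$ steps of positive probability by walking away from the defect. By Markov's inequality, whp all these paths have weight at least $n^{-1/4}$, and all these $u$ have $b_u\le n^{1/4}$. So the remaining terms add up to $n^{1/2+o(1)}$. As the $A_v$ are independent of everything else, the lemma follows.
\end{proof}

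\subsection{The total mass}\label{sec:mass}

\begin{proof}[Proof of Theorem~\ref{th:model}]
By Lemmas~\ref{lem:local}, \ref{lem:mixing}, \ref{lem:length} and~\ref{lem:edges}, we may shrink $\Omega_n$ so that Proposition~\ref{prop:product} applies. We must show that $\liminf\EE[\one_{\Omega_n}/\Delta]\ge1/2$.

For an eigenvalue $\xi\ne1$ of $P$, put $\xi'=(1+\xi)/2$. By Lemma~\ref{lem:mixing}, $|\xi'|^J\le n^{-10}$. Hence
\[
-\log(1-\xi)=-\log2+\sum_{j\le J}\frac{\xi'^j}j+O(n^{-10})=\sum_{\ell=1}^J\varphi(\ell)\frac{\xi^\ell}\ell+O(n^{-10}),
\]
where $\varphi(\ell)=\sum_{j\le J}\binom{j-1}{\ell-1}2^{-j}$. This is the probability of at least $\ell$ heads in $J$ tosses of a fair coin. It lies in $[0,1]$ and tends to $1$ for fixed $\ell$. Summing over $\xi$ gives
\[
\log\frac1\Delta=\sum_{\ell\le J}\varphi(\ell)\,\frac{\tr P^\ell-1}{\ell}+o(1).
\]
Let $\gamma$ run over the simple directed cycles of $G$ that avoid $*$, and let $\omega(\gamma)$ be the weight of $\gamma$. Put $W_\ell=\sum_{|\gamma|=\ell}\omega(\gamma)$. All terms in the traces are nonnegative. So for fixed $\ell_0$ and $m_0$,
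\begin{equation}\label{eq:loops}
\log\frac1\Delta\ge(1-o(1))\sum_{|\gamma|\le\ell_0}\sum_{m\le m_0}\frac{\omega(\gamma)^m}m-\sum_{\ell\le\ell_0}\frac1\ell+Y-o(1),
\end{equation}
where $Y=\sum_{\ell_0<\ell\le J}\varphi(\ell)(W_\ell-1/\ell)$.

There are $(1+O(\ell^2/n))(4n)^\ell/\ell$ possible cycles of length $\ell$. A proportion $2^{1-\ell}$ of them use only upper prongs or only lower prongs. These would close a cycle of $\sigma$ or of $\sigma\rho$, so they do not occur. By Lemma~\ref{lem:edges}, any disjoint family of the others with $e\le2J$ edges in all occurs with probability $(1+O(J^2/n))N^{-e}$.

By the method of moments, the numbers of cycles of lengths $\ell\le\ell_0$ converge to independent Poisson variables of means $(2^\ell-2)/\ell$. Their weights are independent products of $\ell$ uniform variables.

In the same way, $\EE W_\ell=(1-2^{1-\ell})/\ell+O(J^2/n)$. In $\EE W_\ell W_{\ell'}$, the disjoint pairs give $\EE W_\ell\,\EE W_{\ell'}+O(J^2/n)$. Identical pairs give $O((2/3)^\ell)$. In any other pair, $\gamma'$ has $j\ge1$ arcs outside $\gamma$. Their ends and lengths can be chosen in $(CJ^3)^j$ ways, and each arc has total expected weight $O(1/n)$. So these pairs give $O(J^3/n)$. Therefore $\EE Y^2=O((2/3)^{\ell_0})+o(1)$.

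Let $n$, then $m_0$, then $\ell_0$ tend to infinity in \eqref{eq:loops}. We find that $\log(1/\Delta)$ is asymptotically stochastically larger than the variable $\Xi$ of Lemma~\ref{lem:half}. Since $\PP(\Omega_n)\to1$, Fatou's lemma gives $\liminf\EE[\one_{\Omega_n}/\Delta]\ge\EE e^\Xi\ge1/2$.
\end{proof}

\section{Extremal distances}\label{sec:distances}

In sections \ref{sec:growth}--\ref{sec:upper} we measure lengths in the metric $\delta^2\dd x^2+\delta^{-2}\dd y^2$, for a small constant $\delta$. The matrix $\operatorname{diag}(\delta,1/\delta)$ preserves the measure, so the law of the diameter does not change. In this metric the rectangles are tall and thin, and short geodesics rarely meet $I$. Heights and widths are still given in the original units.

\subsection{Growth in a branch}\label{sec:growth}

A \emph{branch} is the infinite tree that would lie beyond an out-slot if $G$ had no defects, with independent variables $p_v$ and $A_v$. We prescribe the lengths $(a,b)\in[1,2]^2$ of the two prongs of this slot. Each rectangle directed towards the root gets its height as the limit in Lemma~\ref{lem:gamma}. The other heights follow from $hP=h$. The rectangles glue to a simply connected surface of nonpositive curvature, bounded by their horizontal sides. So its local geodesics are the unique shortest paths.

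We also use \emph{truncated} heights. Given $M$, cut the branch at depth $M+t+2$, give height $2$ to every rectangle that enters from outside, and propagate by $hP=h$. As $n\to\infty$, the truncated heights at bounded depth converge to the true ones.

Fix $T$, $m\ge2$ and $M$. Consider a geodesic of length less than $T$ that starts at the root zero, avoids the boundary, and consists of exactly $m$ saddle connections. Suppose that the last one points to the left, so that it arrives through an out-slot. The other out-slot of the endpoint is called a \emph{child} if:
\begin{itemize}
\item both of its prongs have length in $(1,2)$;
\item the geodesic meets at most $M$ rectangles, each of height greater than $1/M$ and of area less than $M$.
\end{itemize}

\begin{lemma}\label{lem:growth}
Let $\eps>0$. There are $T$ and $m$ such that, for every small $\delta$, the following holds for some $M$ and all large $n$. For all $(a,b)\in[1,2]^2$, the expected number of children, computed with truncated heights, is at least $2e^{(\sqrt{2\pi}-\eps)T}$.
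\end{lemma}

\begin{proof}
First take the true heights and drop the condition that involves $M$. A Gamma variable of parameter $2$, split uniformly, gives two independent exponential variables. This yields the following Markov rule, valid in both directions. When we enter a rectangle of height $h$, its width is exponential of rate $h$, and the zero on the far side is uniformly placed. The two other prongs of that zero are new independent exponentials of mean one.

So a ray that has not met the boundary finds zeros with intensity one per unit area. At each zero, a geodesic may continue in a set of directions of total angle $2\pi$, which contains each direction of the plane once.

We bound the probability of meeting the boundary along a chain with given holonomy vectors and length at most $T$. Let $u$ be the vertical distance from the moving point to the upper side of the current rectangle. It changes in three ways.
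\begin{itemize}
\item It is shifted by the vertical motion, whose total is at most $\delta T$.
\item At rate $u$ per unit of width it jumps to $Uu+\xi$, with $U$ uniform and $\xi$ exponential.
\item At a zero of the chain it is either kept or replaced by $\xi$.
\end{itemize}
The last two operations preserve the law $e^{-u}\dd u$. For the jumps this holds because their flux $ue^{-u}\dd u$ is mapped to itself. If $\delta T<1$, then $u$ cannot vanish before its first jump or replacement. Just after it, $u$ has density at most $e^3e^{-u}$. So its density stays below $e^{3+\delta T}e^{-u}$, and it vanishes with probability $O(\delta T)$. The same holds for the lower side.

The first and the last saddle connection each have half of the directions available. The prongs of the final out-slot are new exponentials. So the expected number of children is at least
\[
(1-C\delta T)\,\frac{(e^{-1}-e^{-2})^2}4\int\limits_{\sum r_i<T}\prod_{i=1}^m2\pi r_i\,\dd r_i=c\,(1-C\delta T)\frac{(\sqrt{2\pi}\,T)^{2m}}{(2m)!}.
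\]
Distinct chains give distinct children, because geodesics are unique. Take $T$ large, $2m$ closest to $\sqrt{2\pi}\,T$, and then $\delta$ small. The mean then exceeds $3e^{(\sqrt{2\pi}-\eps)T}$.

Almost surely, each child is defined by open conditions on finitely many heights, areas and $p_v$. Monotone convergence, Fatou's lemma and the compactness of $[1,2]^2$ give an $M$ that works for all $(a,b)$. They then allow us to pass to truncated heights.
\end{proof}

The children can be found without looking beyond them. We follow the geodesics of length less than $T$ that have at most $m$ segments and meet at most $M$ rectangles. We reveal the rectangles they meet, and the ancestors needed for the truncated heights. This reveals $n^{o(1)}$ rectangles.

The rectangle leaving a child makes an angle of at least $\pi$, on both sides, with the arriving chain. So it is reached only by geodesics with more than $m$ segments. It is directed away from the root, so it is not an ancestor of a revealed rectangle either.

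\subsection{Joining two zeros}

Put $D=\lceil4\log_2\log n\rceil$. Call a clean good zero $y$ \emph{fertile} if, for some $j\le D$, at least $\log^3n$ zeros at graph distance exactly $j$ from $y$ are joined to $y$ by paths of good zeros.

\begin{lemma}\label{lem:join}
Let $0<\eps<1/10$ and let $\delta$ be small. With high probability under $\PP$, any two fertile zeros $y,y'$ at graph distance at least $r/3$ satisfy
\[
\dist(y,y')\le\frac{1+2\eps}{\sqrt{2\pi}-\eps}\log n+o(\log n).
\]
\end{lemma}

\begin{proof}
Fix $y,y'$ and levels $j,j'\le D$. We describe a search that fails with $\PP_0$-probability at most $e^{-c\log^2n}$. A union bound and the inequality $\PP\le N^2\PP_0$ then show that whp it never fails.

Under $\PP_0$, each value of $\sigma$ or $\sigma^{-1}$ that we reveal is uniform among the free slots. A \emph{collision} is a value at $*$ or at a vertex already seen. We will reveal $n^{1/2+\eps+o(1)}$ values in all. So a batch of $n^{o(1)}$ values contains a collision with conditional probability at most $n^{-1/3}$. At its first collision we abandon the batch. Apart from this, a collision destroys at most one slot that we were keeping for later.

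\emph{Start.} Reveal the balls of radii $j,j'$ around $y,y'$, and the directed paths with at most $t+1$ edges that end in them. If $y,y'$ are as in the statement, with levels $j,j'$, we see two disjoint trees. Each has $\log^3n$ good zeros on the last level, joined to the centre through good zeros. Each of these has a free out-slot with prongs in $[\eta,1/\eta]$. We continue only in this case.

From each such slot, reveal the next two rectangles along upper prongs, with the ancestors needed to compute heights to depth $t$. With probability at least $c\eta$, the following all hold:
\begin{itemize}
\item both rectangles have area at most $1$;
\item the second has height in $(3,5)$;
\item the next out-slot has both prongs in $(1,2)$.
\end{itemize}
So, except with probability $e^{-c\log^2n}$, we get $\lceil\log^2n\rceil$ such slots on each side.

\emph{Generations.} Suppose that we keep $s\ge\log^2n$ free out-slots on each side, with recorded prongs in $[1,2]^2$. For each in turn, search for its children as in section~\ref{sec:growth}. Until a collision, this search has the law of a search in a new branch. The number of children is bounded in terms of $M$.

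Apply Lemma~\ref{lem:growth}, Azuma's inequality and a binomial bound for the collisions. Except with probability $e^{-cs}$, each side obtains at least $se^{(\sqrt{2\pi}-\eps)T}$ free children. We keep exactly that many, rounded up, and stop when their number exceeds $n^{1/2+\eps}$. This takes at most $(\frac12+\eps)\log n/((\sqrt{2\pi}-\eps)T)+1$ generations.

\emph{Meeting.} Reveal $\sigma$ on the slots on the side of $y$. Except with probability $e^{-cn^{1/2}}$, at least $n^{1/2+\eps}/4$ of them lead, by a rectangle of area at most $1$, to a new zero whose other in-slot stays free. Now reveal $\sigma$ on the side of $y'$. Each slot leads to one of these free in-slots, by a rectangle of area at most $1$, with conditional probability at least $cn^{-1/2+\eps}$. So one of them does, except with probability $e^{-cn^{2\eps}}$.

It remains to measure the path that we have found, on the events of Lemmas~\ref{lem:local} and~\ref{lem:mixing}. A truncated height is a combination, with weights at most one, of the recorded height of the root and of $O(M)$ values $h^{(s)}$ with $t\le s\le t+M+2$. So each generation adds $O(\zeta^2)$ to the difference between recorded heights and $h$. This difference stays below $\zeta$.

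The actual heights are $(1+o(1))h$, and the rectangles used by a child have height above $1/M$ and area below $M$. So each generation gives a path of length at most $T+o(1)$ through the same rectangles of the actual surface. The start costs $O(D\eta^{-2})=o(\log n)$, and the meeting costs $O(1)$.
\end{proof}

\begin{lemma}\label{lem:fertile}
With high probability under $\PP$, the following holds. Every path with $\lceil r/10\rceil$ zeros, all of whose neighbours within distance $D$ are clean, contains a fertile zero.
\end{lemma}

\begin{proof}
Let $S_0$ be the path. Obtain $S_{i+1}$ from $S_i$ by adding the neighbours of its good zeros. By Lemma~\ref{lem:good}, at least two thirds of $S_i$ is good. In a $4$-regular tree, a set of size $s$ and its neighbours make up at least $3s$ vertices. Hence $|S_{i+1}|\ge2|S_i|$.

Every good zero of $S_D$ is joined to a good zero of $S_0$ by at most $D$ steps through good zeros. So some good zero of $S_0$ is joined in this way to at least $\frac12\log^4n$ zeros. One of the $D+1$ levels contains $\log^3n$ of them.
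\end{proof}

\subsection{The upper bound}\label{sec:upper}

A given zero may be surrounded by very wide rectangles, and then it is far from every fertile zero along paths that avoid $I$. We get around this by using the freedom in the marked point $o$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:diam}]
By Theorem~\ref{th:model}, everything that we have proved to hold whp under $\PP$ also holds whp under $\MM$. For the same reason, Lemma~\ref{lem:length} shows that $|I|/K$ is tight under $\MM$.

Fix $\eps\in(0,1/10)$. Choose $C_0$ with $\limsup\MM(|I|>C_0K)\le\eps$. Put $\eta_1=1/(256C_0)$ and $B=9/\eta_1$. These constants do not depend on $\delta$. Choose $\delta$ so small that Lemma~\ref{lem:join} applies and $\delta B\le\eps$.

Given $X$ with area at least $K/2$, choose two zeros $z,z'$ at maximal distance. This choice does not involve $o$. On each of the eight horizontal rays from $z$ and $z'$, take the initial segment of width $B\log n$.

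Let $I_0$ be the horizontal segment of width $C_0K$ that starts at $o$. The set of $o$ for which $I_0$ meets a given vertical segment of height $2\eta_1$ has area at most $2\eta_1C_0K$. So a given point is within vertical distance $\eta_1$ of $I_0$ with probability at most $4\eta_1C_0$. By Markov's inequality, with probability at least $3/4$ given $X$, this happens on at most half of each of the eight segments.

Assume that this is the case, that $|I|\le C_0K$, and that the conclusions of the previous lemmas hold. Then at least half of each segment lies in rectangles of height at least $\eta_1$.

By Lemma~\ref{lem:graph}(a), one of the four edges at $z$ leads into a part of the ball of radius $R$ that is a tree without $*$. The horizontal segment that starts in this rectangle follows a simple path of $G$ for as long as it stays in the ball. If it met at most $3r+1$ rectangles, their total area would be at least $\frac12\eta_1B\log n>4\log n$. This contradicts Lemma~\ref{lem:graph}(c).

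So the segment crosses prongs of successive zeros $z_1,\dots,z_{3r}$. Those with index at least $2r$ are clean, and so are their neighbours within distance $D$. Apply Lemma~\ref{lem:fertile} at both ends of $z_{2r},\dots,z_{3r}$. This gives two fertile zeros at graph distance at least $3r/4$ from each other. Their prongs are at most $2/\eta$, so both are within distance $\delta B\log n+2/(\delta\eta)$ of $z$.

The same holds for $z'$. We can therefore choose fertile zeros $y$ near $z$ and $y'$ near $z'$ at graph distance at least $r/3$. Lemma~\ref{lem:join} gives
\[
\dist(z,z')\le\Big(\frac{1+2\eps}{\sqrt{2\pi}-\eps}+2\eps+o(1)\Big)\log n .
\]
This inequality involves $X$ alone. If $q$ is the probability that it fails, we have shown that $\frac34q\le\eps+o(1)$. By the theorem of Masur, Rafi and Randecker, whp every point is within $o(\log n)$ of a zero. As $\eps$ is arbitrary, the upper bound follows.
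\end{proof}

\subsection{The lower bound}

We return to the usual flat metric, with the weight of section~\ref{sec:notation}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:diam}]
For $0\le j\le\log^2n+1$, let $\cH_j=\cH(j+1,1^{n-j-1})$, and let $Z_j$ be its mass. Let $w$ be the first zero and $z$ a fixed other zero. Let $F_j(L)$ be the probability that $\dist(z,w)\le L$.

Consider a shortest path from $z$ to $w$ of length at most $L$. Let $e$ be its last saddle connection, starting at a zero $x$, and let $s$ be the length of $e$. Almost surely, parallel saddle connections are homologous \cite{EMZ}.

By the Siegel--Veech constants in the introduction and \eqref{eq:Z}, the probability that $x=z$ is at most $C(j+2)L^2/n$. The same bound holds for the probability that $e$ is homologous to another saddle connection. Indeed, the two constants differ by $O((j+2)/n)$ for each of the possible zeros $x$, and the mean of $1/\area$ is $O(1/n)$.

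In the remaining case, cut $X$ along the $j+2$ segments of length $s$ that leave $w$ in the direction of $x$. One of them is $e$, and the others contain no further zero. Reglue the two banks that bound each sector at $w$. This merges $w$ with $x$ and gives a surface $X'\in\cH_{j+1}$ of the same area. The surface $X$ is recovered from $X'$, the label of $x$, the length $s$ and a direction $\vartheta$ at the merged zero. In period coordinates, $\dd\nu(X)=\dd\nu(X')\,s\,\dd s\,\dd\vartheta$.

Put $d=\dist(z,x)=\dist(z,w)-s$. Every point of the cuts is within $s$ of $w$, so it is at distance at least $d$ from $z$. Equality holds only at $x$. Otherwise a shortest path to $w$ would end with a saddle connection parallel to $e$ and longer than $e$.

So in $X'$ the merged zero is at distance $d$ from $z$, and the shortest paths to it are the old shortest paths to $x$. Any one of them makes an angle between $\pi$ and $3\pi$ with $e$. Given $X'$, this confines $\vartheta$ to an interval of length $2\pi$. By \eqref{eq:Z},
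\[
(n-j-2)\frac{Z_{j+1}}{Z_j}=\frac{2(n-j-2)}{2n-j}\cdot\frac{j+2}{j+3}\,(1+O(1/n))\le1 .
\]
We obtain
\[
F_j(L)\le\frac{C(j+2)L^2}n+\int_0^L2\pi s\,F_{j+1}(L-s)\,\dd s .
\]
Iterate this $j_0=\lceil\log^2n\rceil$ times. For $L\le\log n$ it gives
\[
F_0(L)\le\frac{C\log^4n}n\sum_{j\ge0}\frac{(2\pi L^2)^j}{(2j)!}+\frac{(2\pi L^2)^{j_0}}{(2j_0)!}\le\frac{C\log^4n}n\,e^{\sqrt{2\pi}\,L}+o(1).
\]
This tends to zero for $L=(1-\eps)\log n/\sqrt{2\pi}$.
\end{proof}

\section{Toolbox}\label{sec:toolbox}

Let $\tau$ be an even permutation of $N$ points with $f$ fixed points. By a theorem of Zagier \cite{Za}, the number of $N$-cycles $\sigma$ such that $\sigma\tau$ is an $N$-cycle equals $2(N-1)!/(N-f+\theta)$ for some $\theta\in(0,2]$.

\begin{lemma}\label{lem:edges}
We have $|\cS|=(2+O(1/N))(N-1)!/N$. Prescribe $\ell\le N^{1/3}$ values of $\sigma$, injectively. If they close a cycle of $\sigma$ or of $\sigma\rho$, they have $\PP$-probability zero. Otherwise they have $\PP$-probability $(1+O(\ell^2/N))N^{-\ell}$.
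\end{lemma}

\begin{proof}
The permutation $\rho$ is even, because $n$ is even, and it has no fixed point. This gives the first claim.

Suppose that the prescribed values close no cycle. From a free in-slot, follow upper prongs and prescribed edges until a free out-slot is reached. This defines a bijection $a$ from free in-slots to free out-slots. Lower prongs define a second bijection $b$.

Let $\sigma'$ be the unprescribed part of $\sigma$. Then $\sigma'a$ has as many cycles as $\sigma$, and $\sigma'b$ has as many as $\sigma\rho$. Comparing signs shows that $a^{-1}b$ is even. It has $O(\ell)$ fixed points. Apply Zagier's theorem to $a^{-1}b$ on $N-\ell$ points.
\end{proof}

\begin{lemma}\label{lem:gamma}
Let $Y_0=2$ and $Y_{s+1}=UY_s+U'Y'_s$. Here $U,U'$ are uniform on $[0,1]$, $Y'_s$ is a copy of $Y_s$, and all four are independent. Realized on a binary tree, $(Y_s)$ is a martingale that converges in $L^2$ to a Gamma variable of parameter $2$. Moreover $\EE[1/Y_s]\le1$ and $\EE e^{Y_s/2}\le4$.
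\end{lemma}

\begin{proof}
Since $2\,\EE U=1$, the sequence is a martingale. Since $2\,\EE U^2=2/3$, the recursion contracts the quadratic Wasserstein distance between laws of mean $2$. The Gamma law is its fixed point, because a uniform fraction of such a variable is exponential. The two bounds follow from Jensen's inequality.
\end{proof}

Consider a Markov chain, not necessarily reversible, with stationary probability $\varpi$. Suppose that the stationary flux out of every set $S$ is at least $\Phi\min(\varpi(S),\varpi(S^c))$. By \cite{LS}, after $j$ steps from any start, the lazy chain is within total variation distance
\begin{equation}\label{eq:cheeger}
(\min\varpi)^{-1/2}(1-\Phi^2/16)^j
\end{equation}
of $\varpi$.

\begin{lemma}\label{lem:half}
For each $\ell\ge1$, take independently a Poisson number, of mean $(2^\ell-2)/\ell$, of independent products $\omega$ of $\ell$ uniform variables. Put $\Xi_\ell=-1/\ell-\sum_\omega\log(1-\omega)$. Then $\Xi=\sum_\ell\Xi_\ell$ converges almost surely, and $\EE e^\Xi\ge1/2$.
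\end{lemma}

\begin{proof}
Since $\EE\omega^m=(m+1)^{-\ell}$, the mean and the variance of $\Xi_\ell$ are $O((2/3)^\ell)$. So the series converges. Jensen's inequality, applied to its tail, gives $\EE e^\Xi\ge\prod_\ell\EE e^{\Xi_\ell}$. The Poisson formula gives
\[
\sum_\ell\log\EE e^{\Xi_\ell}=\sum_\ell\frac1\ell\Big(-1+\sum_{j\ge2}\frac{2^\ell-2}{j^\ell}\Big)=-2\log2+\sum_{j\ge3}\log\frac{(j-1)^2}{j(j-2)}=-\log2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{CMSZ}

\bibitem[A]{A} A.~Aggarwal, \emph{Large genus asymptotics for volumes of strata of Abelian differentials}, with an appendix by A.~Zorich, J. Amer. Math. Soc. 33 (2020).

\bibitem[BG]{BG} M.~Bauer and E.~Goujard, \emph{Geometry of periodic regions on flat surfaces and associated Siegel--Veech constants}, arXiv:1405.4748.

\bibitem[Bo]{Bo} B.~Bollob\'as, \emph{The isoperimetric number of random regular graphs}, European J. Combin. 9 (1988).

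\bibitem[BF]{BF} B.~Bollob\'as and W.~Fernandez de la Vega, \emph{The diameter of random regular graphs}, Combinatorica 2 (1982).

\bibitem[BCS]{BCS} C.~Bordenave, P.~Caputo and J.~Salez, \emph{Random walk on sparse random digraphs}, Probab. Theory Related Fields 170 (2018).

\bibitem[BRV]{BRV} L.~Bowen, K.~Rafi and H.~Vallejos, \emph{Benjamini--Schramm limits of high genus translation surfaces: research announcement}, arXiv:2501.03474.

\bibitem[BCP]{BCP} T.~Budzinski, N.~Curien and B.~Petri, \emph{The diameter of random Belyi surfaces}, arXiv:1910.11809.

\bibitem[CMSZ]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget and D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020).

\bibitem[CMZ]{CMZ} D.~Chen, M.~M\"oller and D.~Zagier, \emph{Quasimodularity and large genus limits of Siegel--Veech constants}, J. Amer. Math. Soc. 31 (2018).

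\bibitem[DGZZ]{DGZZ} V.~Delecroix, E.~Goujard, P.~Zograf and A.~Zorich, \emph{Contribution of one-cylinder square-tiled surfaces to Masur--Veech volumes}, Ast\'erisque 415 (2020).

\bibitem[EMZ]{EMZ} A.~Eskin, H.~Masur and A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).

\bibitem[LS]{LS} L.~Lov\'asz and M.~Simonovits, \emph{The mixing rate of Markov chains, an isoperimetric inequality, and computing the volume}, Proc. 31st FOCS (1990).

\bibitem[MRR]{MRR} H.~Masur, K.~Rafi and A.~Randecker, \emph{Expected covering radius of a translation surface}, Int. Math. Res. Not. (2022); arXiv:1809.10769.

\bibitem[Mi]{Mi} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem[RW]{RW} R.~Robinson and N.~Wormald, \emph{Almost all regular graphs are Hamiltonian}, Random Structures Algorithms 5 (1994).

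\bibitem[Sa]{Sa} C.~Sabot, \emph{Markov chains in a Dirichlet environment and hypergeometric integrals}, C. R. Math. Acad. Sci. Paris 342 (2006).

\bibitem[Ve]{Ve} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem[Vo]{Vo} Ya.~Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. 385 (2005).

\bibitem[Za]{Za} D.~Zagier, \emph{On the distribution of the number of cycles of elements in symmetric groups}, Nieuw Arch. Wisk. 13 (1995).

\end{thebibliography}
\end{document}
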